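\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}{Claim}[section]
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Characterizations of the boundary Harnack principle]{Characterizations of the boundary Harnack principle in arbitrary domains}
\author{Claude}
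\date{Autonomous unpublished manuscript}

\begin{abstract}
Aikawa [Bull. London Math. Soc. 2004] showed that the scale-invariant boundary Harnack principle characterizes uniformity among bounded John domains with the capacity density condition. Recently, Hara [arXiv 2026] extended this to the $p$-Laplacian, under the same two assumptions. For general domains, uniformity is sufficient but not necessary.

In this article, we determine all domains in $\R^n$ on which the principle holds: they are the domains in which any two points are joined by a uniform chain of balls, in each of which the complement has small $p$-capacity. The equivalence is quantitative. It applies to Euclidean and to inner distances, and to all homogeneous operators of $p$-Laplace type, and it is new for the Laplacian. As applications, we remove the John assumption from the theorems of Aikawa and Hara, and we prove that on every domain the principle is stable under changes of the operator and under bi-Lipschitz maps.
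\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

This paper is about the geometry of the domains that satisfy the scale-invariant boundary Harnack principle. Let $n\geq2$ and let $\Omega\subsetneq\R^n$ be a domain. The \emph{inner distance} $\sigma(x,y)$ and the \emph{inner diameter distance} $\rho(x,y)$ are the infima of the lengths and of the diameters, respectively, of curves joining $x$ and $y$ in $\Omega$. We call a metric $d$ on $\Omega$ \emph{admissible} if
\[
|x-y|\leq d(x,y)\leq\sigma(x,y)\qquad\text{for all }x,y\in\Omega .
\]
The main examples are the Euclidean distance, $\rho$ and $\sigma$.

\begin{defn}\label{def:uniform}
The domain $\Omega$ is \emph{$c$-uniform} if any $x,y\in\Omega$ are the end points of a curve $\gamma\subset\Omega$ such that
\begin{enumerate}
\item $\min\{\ell(\gamma[x,z]),\ell(\gamma[z,y])\}\leq c\dist(z,\partial\Omega)$ for all $z\in\gamma$, and
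\item $\ell(\gamma)\leq c|x-y|$,
\end{enumerate}
where $\ell$ denotes length. It is \emph{$c$-inner uniform} if this holds with $\sigma(x,y)$ in place of $|x-y|$.
\end{defn}

Fix $1<p<\infty$. We consider the equations $\operatorname{div}\cA(x,\nabla u)=0$ of \cite{HKM}. Thus $\cA:\R^n\times\R^n\to\R^n$ is measurable in $x$ and continuous in $\xi$, and for some $\Lambda\geq1$,
\begin{gather*}
\cA(x,\xi)\cdot\xi\geq\Lambda^{-1}|\xi|^p,\qquad |\cA(x,\xi)|\leq\Lambda|\xi|^{p-1},\qquad \cA(x,t\xi)=t|t|^{p-2}\cA(x,\xi)\quad(t\neq0),\\
(\cA(x,\xi)-\cA(x,\xi'))\cdot(\xi-\xi')>0\quad(\xi\neq\xi').
\end{gather*}
This class contains the $p$-Laplacian and, for $p=2$, every uniformly elliptic operator $\operatorname{div}(a(x)\nabla u)$, symmetric or not. Put $B_d(x,R)=\{y\in\Omega:d(x,y)<R\}$. Let $\cH_d(x,R)$ be the set of nonnegative continuous weak solutions $u$ in $B_d(x,R)$ that vanish on $\partial\Omega$, in the sense that
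\[
(R'-d(x,\cdot))_+\,u\in W^{1,p}_0(B_d(x,R))\qquad\text{for all }R'<R .
\]

\begin{defn}[BHP]\label{def:BHP}
We say that $(\Omega,d)$ satisfies the \emph{scale-invariant boundary Harnack principle} for $\cA$, BHP for short, if there are $A,C_0\geq1$ such that
\[
u(x)v(y)\leq C_0\,u(y)v(x)
\]
whenever $x\in\Omega$, $0<Ar<\diam\Omega$, $y\in B_d(x,r)$ and $u,v\in\cH_d(x,Ar)$.
\end{defn}

Up to the constants, this is the usual formulation with positive solutions and balls centered on the boundary. Indeed, Harnack's inequality takes care of balls far from the boundary, and on a component where $u$ or $v$ vanishes one may replace it by an arbitrarily small multiple of a positive solution.

For harmonic functions, the BHP was proved on Lipschitz domains by Ancona, Dahlberg and Wu \cite{An,Da,Wu}, on NTA domains by Jerison and Kenig \cite{JK}, on uniform domains by Aikawa \cite{A01}, and, with $d=\rho$, on inner uniform domains by Aikawa, Lundh and Mizutani \cite{ALM}. See \cite{BM,Ch,LS} for Dirichlet spaces, and \cite{LN} for the $p$-Laplacian on Lipschitz domains.

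The known converse results involve capacity. For a Euclidean ball $B$ of radius $r$, put
\[
\kappa(B)=\kappa_p(B)=r^{p-n}\capa_p(\overline B\setminus\Omega,2B),
\]
where $\capa_p(K,U)=\inf\{\int|\nabla\varphi|^p:\varphi\in C_c^\infty(U),\ \varphi\geq1\text{ on }K\}$. The \emph{$p$-capacity density condition} ($p$-CDC) requires a positive lower bound for $\kappa(B(\xi,r))$ over all $\xi\in\partial\Omega$ and $0<r<\diam\Omega$. It always holds when $p>n$. A \emph{John domain} is one that satisfies condition (1) of Definition \ref{def:uniform}.

\begin{Thm}[\cite{A04}; see also \cite{A08}]\label{thm:A}
Let $\Omega$ be a bounded John domain with the $2$-CDC. The Euclidean BHP for the Laplacian holds if and only if $\Omega$ is uniform. The BHP with $d=\rho$ holds if and only if $\Omega$ is inner uniform.
\end{Thm}

Very recently, Hara obtained the nonlinear counterpart.

\begin{Thm}[{\cite[Theorems 1, 6 and 10]{Ha}}]\label{thm:B}
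Uniform domains satisfy the Euclidean BHP for every $\cA$. A bounded John domain with the $p$-CDC that satisfies the Euclidean BHP for the $p$-Laplacian is uniform.
\end{Thm}

Both converses assume one of the two conditions that define uniformity. For a different property, the doubling of harmonic measure, Azzam \cite{Az} removed a John assumption of this kind while keeping the CDC. The CDC cannot simply be dropped, because deleting a closed polar set preserves the BHP and may destroy uniformity. Polar sets are not the only obstruction: there is a John domain with the BHP that cannot be made uniform by adding a polar set \cite[Section 7]{Ha}. These results leave the following question open.

\begin{Ques}\label{ques}
Which domains satisfy the BHP? Does the answer depend on the operator?
\end{Ques}

We answer Question \ref{ques} by means of the following notion. Call a ball $B$ \emph{$\eta$-clear} if $\kappa(B)\leq\eta$. Such balls are familiar from Molchanov's theory of negligible sets; see \cite{MS}.

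\begin{defn}\label{def:cap uniform}
A \emph{chain} is a sequence of balls $B_i=B(z_i,r_i)$, $0\leq i\leq N$, with
\[
r_i/2\leq r_{i+1}\leq2r_i\qquad\text{and}\qquad|z_i-z_{i+1}|\leq\tfrac14\min\{r_i,r_{i+1}\}.
\]
It \emph{joins} $x$ to $y$ if $z_0=x$, $z_N=y$ and $\overline{B_0}\cup\overline{B_N}\subset\Omega$. We say that $(\Omega,d)$ is \emph{$(\eta,c)$-uniform} if any two distinct points $x,y\in\Omega$ are joined by a chain of $\eta$-clear balls such that
\begin{enumerate}
\item $\min\{\sum_{j\leq i}r_j,\ \sum_{j\geq i}r_j\}\leq c\,r_i$ for all $i$, and
\item $\sum_jr_j\leq c\,d(x,y)$.
\end{enumerate}
\end{defn}

If all the balls were required to lie in $\Omega$, this would be a discrete form of Definition \ref{def:uniform}. Our main result makes no assumption on the domain.

\begin{thm}\label{thm:main}
There is $\eta_0=\eta_0(n,p)>0$ such that for every domain $\Omega\subsetneq\R^n$, every admissible metric $d$ and every $\cA$, the following are quantitatively equivalent:
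\begin{enumerate}
\item $(\Omega,d)$ satisfies the BHP for $\cA$;
\item for each $\eta>0$, there is $c\geq1$ such that $(\Omega,d)$ is $(\eta,c)$-uniform;
\item $(\Omega,d)$ is $(\eta_0,c)$-uniform for some $c\geq1$.
\end{enumerate}
\end{thm}

Here ``quantitatively'' means that the constants depend only on one another, on $n,p,\Lambda$, and in (2) on $\eta$. As a first application, we remove the John and boundedness assumptions from Theorems \ref{thm:A} and \ref{thm:B}.

\begin{cor}\label{cor:CDC}
Suppose that $p>n$ or, more generally, that $\Omega$ satisfies the $p$-CDC. Then the Euclidean BHP for $\cA$ holds if and only if $\Omega$ is uniform, and the BHP with $d=\sigma$ or $d=\rho$ holds if and only if $\Omega$ is inner uniform, quantitatively.
\end{cor}

The second application is the stability of the principle.

\begin{cor}\label{cor:stable}
Let $\Omega\subsetneq\R^n$ be any domain.
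\begin{enumerate}
\item If $(\Omega,d)$ satisfies the BHP for one operator with exponent $p$, then it does so for every operator with exponent $q\in(1,p]$.
\item The BHP with $d=\rho$ is equivalent to the BHP with $d=\sigma$.
\item The Euclidean BHP and the BHP with $d=\sigma$ are preserved by bi-Lipschitz homeomorphisms between domains.
\end{enumerate}
\end{cor}

Example \ref{ex} gives a smooth domain that is not inner uniform and satisfies the BHP exactly when $p\leq n$.

The main work lies in the implication ``(1) $\Rightarrow$ (2)''. One step uses the packing argument by which Gao, Guo, Huang and Wang \cite{GGHW} characterized uniform domains in doubling spaces. They sample a curve of controlled diameter at many well separated levels of a length functional, and use the John condition to attach a ball of definite size to each sample. By doubling, two of these balls meet, which contradicts a local comparison lemma. Lemma \ref{lem:packing} is this argument in its simplest form. Since we have no John condition, we first prove Lemma \ref{lem:grow}: the BHP bounds the growth of a potential, a volume count shows that most levels of a weighted length are thin, and a thin level produces a large clear ball. In Lemma \ref{lem:link} we count once more, with scales in place of levels and energy in place of volume, to join clear balls by chains.

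For ``(3) $\Rightarrow$ (1)'', the difficulty is that Harnack's inequality fails in clear balls. We replace it by a statement in measure. The Carleson estimate then follows by the classical argument of \cite{CFMS}. The final step is the De Giorgi iteration of Hara \cite[Section 3]{Ha}, including his identity for three levels of the quotient. His weighted Sobolev inequality relies on the porosity of $\partial\Omega$, which may fail here, so we use a Poincar\'e inequality at a variable scale instead.

\medskip
\textbf{Structure.} Section \ref{sec-2} collects the basic estimates, and Section \ref{sec-3} contains the proofs of the main results. Two auxiliary lemmas on clear balls are proved in the appendix.

\smallskip
\textbf{Notations.} Balls without a subscript, $\diam$ and $\dist$ are Euclidean, and $|E|$ is Lebesgue measure. Functions in $W_0^{1,p}$ are extended by zero. Solutions are taken continuous, supersolutions are taken lower semicontinuously regularized, and suprema are essential. We write $a\lesssim b$ if $a\leq Cb$, where $C$ depends only on $n,p,\Lambda$ and the constants fixed in the context. Our class of operators is invariant under dilations, so we rescale freely.

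\section{Some basic estimates}\label{sec-2}

We use the following standard facts. For (F1)--(F3), see \cite[Chapters 3 and 6]{HKM}.

\begin{itemize}
\item[(F1)] Let $u\in W^{1,p}(U)$ be a nonnegative solution in $U$. If $\chi\geq0$ and $\nabla\chi$ are bounded and $u\chi\in W_0^{1,p}(U)$, then $\int|\nabla(u\chi)|^p\lesssim\int u^p|\nabla\chi|^p$. If $v$ is a positive supersolution in $U$ and $\varphi\in W^{1,p}_0(U)$, then $\int|\varphi|^p|\nabla\log v|^p\lesssim\int|\nabla\varphi|^p$.

\item[(F2)] A nonnegative subsolution $u$ in $2B$ satisfies $\sup_Bu^p\lesssim|B|^{-1}\int_{2B}u^p$. If $v$ is a nonnegative supersolution in $2B$ and $|\{v\geq t\}\cap B|\geq\delta|B|$, then $v\geq t/C(\delta)$ in $B$. A nonnegative supersolution in a domain is positive or identically zero.

\item[(F3)] Let $U,O$ be open, and let $u\geq0$ be a solution in $U\cap O$ with $u\zeta\in W_0^{1,p}(U\cap O)$ for all $\zeta\in C_c^\infty(O)$. Then its zero extension is a subsolution in $O$. A compact subset $K$ of a bounded open set $W$ has a \emph{potential} $v\in W_0^{1,p}(W)$. It is a supersolution in $W$ and a solution in $W\setminus K$, with $0\leq v\leq1$, $v=1$ a.e.\ on $K$, and $\int|\nabla v|^p\lesssim\capa_p(K,W)$. In particular, $v$ is a subsolution in $\R^n\setminus K$.

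\item[(F4)] (Maz'ya's inequality \cite{Ma}) If $B$ has radius $r$ and $\psi\in W^{1,p}(2B)$ vanishes quasieverywhere on $\overline B\setminus\Omega$, for instance if $\psi\in W_0^{1,p}(\Omega)$, then $\kappa(B)\int_{2B}|\psi|^p\lesssim r^p\int_{2B}|\nabla\psi|^p$.
\end{itemize}

The next two lemmas are proved in the appendix.

\begin{lem}\label{lem:decay}
{\rm(a)} If $B'\subset B$ and the ratio of their radii is at most $L$, then $\kappa(B')\leq C(n,p,L)\kappa(B)$.

{\rm(b)} Suppose that $B$ is not $\eta$-clear and that $v\in W_0^{1,p}(\Omega)$ is a bounded nonnegative subsolution in $4B$. Then $\sup_Bv\leq(1-\gamma)\sup_{4B}v$, where $\gamma=\gamma(n,p,\Lambda,\eta)>0$.
\end{lem}

\begin{lem}\label{lem:core}
Let $0<\theta\leq\theta_0:=30^{-n}$. There are $\eta_\theta\in(0,\theta]$, depending only on $n,p,\theta$, and $H=H(n,p,\Lambda,\theta)>1$ with the following property. Each $\eta_\theta$-clear ball $B$ of radius $r$ has a \emph{core}, that is, a Borel set $G\subset\Omega\cap\frac12B$ with $|\frac12B\setminus G|\leq\theta|B|$ such that:
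\begin{enumerate}
\item[(a)] $B(z,t)$ is $\theta$-clear for all $z\in G$ and $t\leq r/2$, and $\capa_p(K,\Omega\cap B)\lesssim r^{n-p}$ for all compact $K\subset G$;
\item[(b)] any $z,z'\in G$ are joined in $\Omega\cap B$ by a curve of length at most $2|z-z'|$;
\item[(c)] for each nonnegative supersolution $u$ in $\Omega\cap B$ there is $m=m(u,B)\geq0$ such that
\[
T(u,B):=\{z\in\Omega\cap\tfrac12B:\ m/H\leq u(z)\leq Hm\}
\]
satisfies $|\frac12B\setminus T(u,B)|\leq\theta|B|$;
\item[(d)] for such $u$ and each $0<\delta<1/4$, there is $z\in G$ with $|B(z,\delta r)\setminus T(u,B)|\lesssim\delta\,|B(z,\delta r)|$.
\end{enumerate}
\end{lem}

Once $\theta$ is given, we fix one core for each such ball. Note that
\begin{equation}\label{eq:meet}
T(u,B)\cap T(u,B')\neq\emptyset\quad\Longrightarrow\quad m(u,B)\leq H^2m(u,B').
\end{equation}

The last lemma follows the packing argument of \cite{GGHW}. For John domains, its conclusion goes back to V\"ais\"al\"a \cite{Va}.

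\begin{lem}\label{lem:packing}
Let $a,s>0$ and suppose that $|B_\sigma(z,s)|\geq as^n$ for all $z\in\Omega$. If $x$ and $y$ are joined by a curve in $\Omega\cap B(x,Ls)$, then $\sigma(x,y)\leq C(n)a^{-1}(L+1)^ns$.
\end{lem}

\begin{proof}
For each integer $j$ with $0\leq2js\leq\sigma(x,y)$, choose a point $y_j$ on the curve with $\sigma(x,y_j)=2js$. The sets $B_\sigma(y_j,s)$ are disjoint and lie in $B(x,(L+1)s)$. So there are at most $C(n)a^{-1}(L+1)^n$ of them.
\end{proof}

\section{Proofs of the main results}\label{sec-3}

We prove Theorem \ref{thm:main} with $\eta_0=\eta_{\theta_0}$. The implication ``(2) $\Rightarrow$ (3)'' is trivial. For ``(1) $\Rightarrow$ (2)'', we shall show that
\begin{itemize}
\item[i)] near each sufficiently clear ball there is an equally clear ball of twice the radius;
\item[ii)] two such balls at bounded inner distance are linked by a short chain of $\eta$-clear balls.
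\end{itemize}

\subsection{Three technical lemmas}\label{sub-1}

In this subsection, $(\Omega,d)$ satisfies the BHP with constants $A$ and $C_0$, and $\eta>0$ is fixed. Put $\tau=1/(4A)$. By Lemma \ref{lem:decay}(a), we can fix $\theta\leq\min\{\theta_0,\frac1{10}(\tau/8)^n\}$ so small that
\begin{equation}\label{eq:sub}
\text{a ball of radius $t$ inside a $\theta$-clear ball of radius at most $100t$ is $\eta$-clear.}
\end{equation}
We call the $\eta_\theta$-clear balls \emph{good}.

Let $B=B(x,r)$ be a good ball with $r\in\{1,2\}$ and core $G$. By the choice of $\theta$, there are points $x_1,x_2\in G\cap\frac13B$ and compact sets $K_1,K_2$ with
\[
|x_1-x_2|\geq\tfrac12,\qquad K_i\subset G\cap B(x_i,\tau/4),\qquad|K_i|\geq4\theta|B| .
\]
By Lemma \ref{lem:core}(b), $K_i\subset B_d(x_i,\tau/2)$. All potentials below are taken in $W=\Omega\cap B(x,R)$ with $R$ large. If $v$ is the potential of $K_i$, then $T(v,B)$ meets $K_i$ in positive measure. Hence $m(v,B)\geq1/H$, and
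\begin{equation}\label{eq:port}
v\geq H^{-2}\quad\text{on }T(v,B).
\end{equation}

We use the BHP in the following way. Let $u,v$ be the potentials of $K,K'$, and suppose that
\begin{equation}\label{eq:rule}
B_d(z,At)\subset W\setminus(K\cup K')\qquad\text{and}\qquad At<\diam\Omega .
\end{equation}
Then $u,v\in\cH_d(z,At)$. So the values of $u/v$ at $z$ and at any $y\in B_d(z,t)$ differ by a factor of at most $C_0$, provided that $u,v$ are positive at both points. Positivity will always hold, because $K$ and $K'$ will have positive measure and lie in the same component of $W$ as the points compared.

\begin{lem}\label{lem:grow}
There is $M\geq1$ with the following property. If $B$ is a good ball of radius $r<\diam\Omega/M$, then there is a good ball $B'$ of radius $2r$ such that the cores satisfy $\sigma(G,G')\leq Mr$.
\end{lem}

\begin{proof}
Let $r=1$. Put $w(z)=1+|z-x_1|$ and
\[
\lambda(y)=\inf_\gamma\int_\gamma\frac{|dz|}{w(z)},
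\]
where $\gamma$ runs over the curves from $x_1$ to $y$ in $\Omega$. Then $|\nabla\lambda|\leq1/w$ a.e., and
\[
\log(1+\sigma(x_1,y))\leq\lambda(y)\leq\sigma(x_1,y).
\]
Let $J$ be a large integer, to be chosen, and put $M=5e^J$. The constants in this proof do not depend on $J$. Since $\diam\Omega>M$, there is a closed ball $K\subset\Omega\setminus\overline B(x_1,2e^J)$. Take $R>M$ so large that $K$ and $G$ lie in one component of $W$. Let $u$ be the potential of $K$, and put $m=m(u,B)$. As $u>0$ on $G$, we have $m>0$.

\begin{cl}\label{cl:growth}
If $\lambda(y)<J$, then $u(y)\leq e^{CJ}m$.
\end{cl}

Put $\varepsilon=\tau/(6A)$. Take a curve from $x_1$ to $y$ of weighted length less than $J$, and cut it into pieces of weighted length at most $\varepsilon/2$. This gives points $z_0=x_1,\dots,z_N=y$ with
\[
N\lesssim J,\qquad w(z_i)<e^J,\qquad d(z_i,z_{i+1})<\varepsilon w(z_i).
\]
Let $j$ be the last index with $d(z_j,\{x_1,x_2\})<\tau$. Write $\{1,2\}=\{k,l\}$, where $d(z_j,x_k)<\tau$, and let $v$ be the potential of $K_l$. For $i\geq j$ we have $d(z_i,x_l)\geq\tau$, and hence
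\[
w(z_i)\leq2+|z_i-x_l|\leq\frac3\tau\,d(z_i,x_l)\leq\frac6\tau\,d(z_i,K_l).
\]
Thus \eqref{eq:rule} holds for $z=z_i$ and $t=\varepsilon w(z_i)$. It also holds for $z=x_k$ and $t=\tau$, since $A\tau=1/4$. Choose $a\in K_k\cap T(u,B)\cap T(v,B)$. Comparing $u/v$ along $a,x_k,z_j,\dots,z_N$ and using \eqref{eq:port}, we obtain
\[
u(y)\leq\frac{u(y)}{v(y)}\leq C_0^{N+2}\,\frac{u(a)}{v(a)}\leq C_0^{N+2}H^3m .
\]
This proves Claim \ref{cl:growth}.

\smallskip
Put $I(k)=\int_{\{\lambda<k\}}u^p$ and $S_k=\{k\leq\lambda<k+1\}$. Since $G\subset\{\lambda<2\}$, we have $I(2)\gtrsim m^p$. By the claim, $I(J)\leq e^{CJ}m^p$. The sets $S_k$ are disjoint. So for each $L\geq1$,
\[
\sum_{k=2}^{J-2}\log\frac{I(k+2)}{I(k)}\lesssim J\qquad\text{and}\qquad\sum_{k=2}^{J-2}|S_k\cap B(x_1,L)|\lesssim L^n .
\]
All terms are nonnegative. Hence some $k\in[2,J-2]$ satisfies both
\[
I(k+2)\lesssim I(k)\qquad\text{and}\qquad|S_k\cap B(x_1,L)|\lesssim L^n/J .
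\]

For $i=k,k+1$, let $\psi_i=u\min\{1,(i+1-\lambda)_+\}\in W_0^{1,p}(\Omega)$. By (F1), $\int|\nabla\psi_i|^p\lesssim\int_{S_i}(u/w)^p$. Fix $q=q(n,p)>p$ with $W^{1,p}(\R^n)\subset L^q(\R^n)$. Then $\|\psi_{k+1}\|_q^p\lesssim I(k+2)$, and $\psi_{k+1}=u$ on $S_k$. We apply H\"older's inequality on $S_k\cap B(x_1,L)$, and use $w\geq L$ on the rest of $S_k$. Since $I(k)\leq\int\psi_k^p$, this gives
\[
\int|\nabla\psi_k|^p\leq\delta\int\psi_k^p,\qquad\text{where }\delta=C\big(L^{-p}+(L^n/J)^{1-p/q}\big).
\]
By Fubini's theorem, some ball $B'=B(x',2)$ satisfies
\[
\int_{2B'}|\nabla\psi_k|^p<2\delta\int_{2B'}\psi_k^p .
\]
Choosing first $L$ and then $J$, we can make $\delta$ as small as we wish. Now (F4) gives $\kappa(B')\lesssim\delta$, and the Poincar\'e inequality gives $|\{\psi_k=0\}\cap2B'|\lesssim\delta$. So for small $\delta$ the ball $B'$ is good, and its core meets $\{\psi_k>0\}\subset B_\sigma(x_1,e^J)$.
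\end{proof}

\begin{lem}\label{lem:tower}
{\rm(a)} Let $x\in\Omega$, and let $s\in(0,\infty)$ satisfy $Ms\leq\diam\Omega$. There are good balls $B^k$ of radius $2^{-k}s$, $0\leq k\leq k_0$, such that $B^{k_0}$ is centered at $x$ and has closure in $\Omega$, and the cores satisfy
\[
\sigma(G^{k+1},G^k)\leq M2^{-k-1}s\qquad\text{and}\qquad G^0\subset B_\sigma(x,Cs).
\]
{\rm(b)} For all $x,y\in\Omega$, we have $\sigma(x,y)\lesssim\min\{d(x,y),\diam\Omega\}$.
\end{lem}

\begin{proof}
(a) Start with a small ball centered at $x$ and apply Lemma \ref{lem:grow} repeatedly. By Lemma \ref{lem:core}(b), $G^k$ has $\sigma$-diameter at most $2^{1-k}s$. Summing a geometric series gives the last inclusion.

(b) By (a), $|B_\sigma(z,s)|\gtrsim s^n$ for all $z\in\Omega$ and all finite $s\leq\diam\Omega$. Let $t=2d(x,y)>0$ and $s=\min\{t,\diam\Omega\}$. By Lemma \ref{lem:packing}, it suffices to join $x$ and $y$ in $\Omega\cap B(x,3As)$. If $2At\geq\diam\Omega$, this set is all of $\Omega$.

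Otherwise, take a potential $u$ of a closed ball in $\Omega\setminus\overline B(x,At)$ that is positive at $x$ and $y$. Let $U$ be the component of $B_d(x,At)$ containing $x$. Both $u\one_U$ and $u-u\one_U$ belong to $\cH_d(x,At)$, and they violate the BHP unless $y\in U$. Thus $y\in U\subset B(x,As)$.
\end{proof}

\begin{lem}\label{lem:link}
For each $M'\geq1$ there is $N$ with the following property. Let $B$ and $B'$ be good balls of radii $r$ and $r'\in\{r,2r\}$, whose cores satisfy $\sigma(G,G')\leq M'r$. Then some chain of at most $N$ $\eta$-clear balls begins with $B$ and ends with $B'$.
\end{lem}

\begin{proof}
Let $r=1$. The constants may now depend on $M'$. For $z\in G$ and $k\geq1$, there is a chain of $O(k)$ $\eta$-clear balls from $B$ to $B(z,4^{-k})$. Indeed, halve the radius until it is $1/4$, move the center to $z$, and continue halving. These balls are $\eta$-clear by \eqref{eq:sub} and Lemma \ref{lem:core}(a). The same holds for $B'$. It is therefore enough to find $k\lesssim1$ and a chain of boundedly many $\eta$-clear balls of radius $4^{-k}$ whose first and last centers lie in $G$ and $G'$.

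\medskip
\textbf{Case I:} there are $z\in G$ and $z'\in G'$ with $|z-z'|\leq1/2$.
\medskip

Each ball of radius $1/4$ centered on the segment $[z,z']$ lies in $B(z,1/2)$ or in $B(z',1/2)$. So it is $\eta$-clear, and we take $k=1$.

\medskip
\textbf{Case II:} $|z-z'|>1/2$ for all $z\in G$ and $z'\in G'$.
\medskip

Choose $x_i,K_i$ for $B$ and $x_i',K_i'$ for $B'$ as above, and put $R=M'+10$. Join $x_1$ to $x_1'$ in $\Omega$ by a curve of length at most $M'+7$. Subdivide it by boundedly many points $z_i$ with $d(z_i,z_{i+1})<\tau/(2A)$. Let $j'$ be the first index with $d(z_{j'},\{x_1',x_2'\})<\tau$, and let $j\leq j'$ be the last one with $d(z_j,\{x_1,x_2\})<\tau$. After relabeling, $d(z_j,x_1)<\tau$ and $d(z_{j'},x_1')<\tau$. The four marked points are at least $2\tau$ apart, so
\[
d(z_i,\{x_2,x_2'\})\geq\tau\qquad\text{for }j\leq i\leq j' .
\]

Let $v$ and $v'$ be the potentials of $K:=K_2$ and $K_2'$. Condition \eqref{eq:rule} holds at these $z_i$ with $t=\tau/(2A)$, and at $x_1$ and $x_1'$ with $t=\tau$. Take $a\in K_1\cap T(v,B)$, and put $E=K_1'\cap T(v',B')$. For $b\in E$, compare $v/v'$ along $a,x_1,z_j,\dots,z_{j'},x_1',b$. By \eqref{eq:port} and $v'\leq1$, we get $v(b)\gtrsim v'(b)v(a)/v'(a)\geq H^{-4}$. Together with Lemma \ref{lem:core}(a), this shows that for some $c_0\gtrsim1$,
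\begin{equation}\label{eq:lower}
v\geq2c_0\ \text{ on }E,\qquad|E|\gtrsim1,\qquad\int|\nabla v|^p\lesssim1 .
\end{equation}

For $k\geq4$, put $s_k=4^{-k}$, and let $Y_k$ be a maximal $s_k$-separated subset of
\[
\{y\in W\setminus K:\ v(y)>c_0\ \text{ and $B(y,s_k)$ is not $\eta$-clear}\}.
\]

\begin{cl}\label{cl:count}
$\sum_{k\geq4}s_k^{n-p}\,\#Y_k\lesssim1$.
\end{cl}

Let $y\in Y_k$. Then $\dist(y,K)>50s_k$, by \eqref{eq:sub} and Lemma \ref{lem:core}(a). So $v$ is a subsolution in $B(y,50s_k)$, and (F2) and (F4) give
\begin{equation}\label{eq:cost}
\int_{B(y,2s_k)}|\nabla v|^p\gtrsim s_k^{n-p}.
\end{equation}
If $z\in B(y,2s_k)$, then $B(z,3s_k)$ contains $B(y,s_k)$ and hence is not $\theta$-clear. By Lemma \ref{lem:decay}(b),
\[
c_0<\sup_{B(z,3s_k)}v\leq(1-\gamma)\sup_{B(z,3s_{k-1})}v .
\]
If this happens at the same $z$ for $l$ values of $k$, then $c_0<(1-\gamma)^l$, so $l\lesssim1$. Thus the balls $B(y,2s_k)$, with $k\geq4$ and $y\in Y_k$, have bounded overlap. Summing \eqref{eq:cost} and using \eqref{eq:lower} proves Claim \ref{cl:count}.

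\smallskip
Let $\delta>0$ be small. By the claim, there is $k\leq5+C/\delta$ with $s^{n-p}\#Y_k\leq\delta$, where $s=s_k$. Put $\varphi=\min\{1,(2-\dist(\cdot,Y_k)/s)_+\}$, with $\varphi=0$ if $Y_k$ is empty. Then $\int(\varphi^p+|\nabla\varphi|^p)\lesssim\delta$. Define
\[
f=(v-c_0-\varphi)_+,\qquad O=\{y\in W\setminus K:f(y)>0\},
\]
and let $V$ be the union of the components of $O$ that meet $E$. If $y\in O$, then $v(y)>c_0$ and $\dist(y,Y_k)>s$. So $B(y,s)$ is $\eta$-clear, by the maximality of $Y_k$.

\begin{cl}\label{cl:reach}
If $\delta$ is small enough, then $V$ contains a point $y$ with $\dist(y,K)<s/4$.
\end{cl}

Suppose not. Take a Lipschitz function $0\leq\chi\leq1$ that vanishes near $K$ and equals $1$ on $V$. The function $\chi f$ lies in $W_0^{1,p}(W\setminus K)$ and is continuous in $W\setminus K$. Hence it lies in $W_0^{1,p}$ of its positivity set, and $V$ is a union of components of that set. Therefore $f\one_V\in W_0^{1,p}(V)$. Testing the equation for $v$ with it gives
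\[
\int_V\cA(x,\nabla v)\cdot\nabla v=\int_V\cA(x,\nabla v)\cdot\nabla\varphi .
\]
Thus $\int_V|\nabla f|^p\lesssim\delta$, and the Poincar\'e inequality in $W$ yields $\int_Vf^p\lesssim\delta$. But $f\one_V+\varphi\geq c_0$ on $E$, so $c_0^p|E|\lesssim\delta$. For small $\delta$, this contradicts \eqref{eq:lower}. Claim \ref{cl:reach} follows.

\smallskip
Fix such a $\delta$. There is a curve in $O$ from a point $y_0\in E\subset G'$ to the point $y$ of Claim \ref{cl:reach}. Let $y_{i+1}$ be the last point of this curve in $\overline B(y_i,s/4)$, and stop on reaching $y$. Apart from the last one, these points are $s/4$-separated, so their number is at most $C(R/s)^n$. The balls $B(y_i,s)$, followed by one ball of radius $s$ centered in $K\subset G$, form the required chain in reverse order.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of {\rm(1) $\Rightarrow$ (2)}]
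Fix $\eta>0$ and distinct points $x,y\in\Omega$. By Lemma \ref{lem:tower}(b), there is $s$ comparable to $\sigma(x,y)$ with $Ms\leq\diam\Omega$, and $s\lesssim d(x,y)$. Let $B_x^k$ and $B_y^k$ be the balls given by Lemma \ref{lem:tower}(a) for $x$ and $y$. The cores of $B_x^0$ and $B_y^0$ are at $\sigma$-distance at most $Cs$. By Lemma \ref{lem:link}, any two neighbors in the finite sequence
\[
\dots,\ B_x^1,\ B_x^0,\ B_y^0,\ B_y^1,\ \dots
\]
are linked by a chain of boundedly many $\eta$-clear balls. Together these chains join $x$ to $y$. In a link next to $B_x^k$ or $B_y^k$, all radii are comparable to $2^{-k}s$. Both conditions of Definition \ref{def:cap uniform} follow by summing a geometric series.
\end{proof}

\begin{proof}[Proof of {\rm(3) $\Rightarrow$ (1)}]
Let $(\Omega,d)$ be $(\eta_0,c)$-uniform. We use Lemma \ref{lem:core} with $\theta=\theta_0$.

Consider a chain $(B_i)$ from $x$ to $y$ as in Definition \ref{def:cap uniform}. We may add successively halved concentric balls at both ends. This makes the end radii as small as we wish, and replaces $c$ by $2c$. For consecutive balls, $\frac12B_i\cap\frac12B_{i+1}$ has measure at least $8^{-n}\max\{|B_i|,|B_{i+1}|\}$. Hence their cores meet, and so do the sets $T(u,B_i)$ and $T(u,B_{i+1})$ for any $u$. With $S_i=r_0+\dots+r_i$, Lemma \ref{lem:core}(b) and \eqref{eq:meet} give
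\begin{equation}\label{eq:chain}
B_i\subset B(x,2S_i),\qquad G_i\subset B_\sigma(x,2S_i),\qquad m(u,B_i)\leq H^{2|i-j|}m(u,B_j).
\end{equation}
In the same way, the original chain shows that $\sigma(x,y)\leq2c\,d(x,y)$. Note also that $S_{i+1}\leq3S_i$ and $S_N\geq4|x-y|$.

Given $x\in\Omega$ and $t<\diam\Omega/3$, choose $y\in\Omega$ with $|x-y|>3t/2$. Take a chain from $x$ to $y$ with $r_0<t$, and stop it at the first index $l$ with $S_l\geq t$. Since $S_N>6t$, condition (1) of Definition \ref{def:cap uniform} gives
\begin{equation}\label{eq:stop}
t\leq S_l<3t\qquad\text{and}\qquad S_i\leq2c\,r_i\quad\text{for }i\leq l .
\end{equation}
In particular,
\begin{equation}\label{eq:volume}
|B_\sigma(x,6t)|\geq|G_l|\gtrsim t^n .
\end{equation}

Now let $x_0\in\Omega$, $Ar<\diam\Omega$ and $u,v\in\cH_d(x_0,Ar)$, where $A>6c$ is to be chosen. Rescale so that $2cr=1$. Then $B_d(x_0,r)\subset B_\sigma(x_0,1)$ and $\diam\Omega>3$. Let $D$ and $D'$ be the components of $\Omega\cap B(x_0,8)$ and $\Omega\cap B(x_0,R_0)$ that contain $x_0$. Here $R_0>8$ is a constant so large that $B(x_0,R_0)$ contains all the balls in the proof of Claim \ref{cl:normal}; it will not depend on $A$. By \eqref{eq:volume} and Lemma \ref{lem:packing}, $D$ has bounded $\sigma$-diameter, and $D'\subset B_d(x_0,Ar/2)$ if $A$ is large. Fix such an $A$, and set $u=v=0$ outside $D'$. Then $u$ and $v$ belong to $W^{1,p}(B(x_0,R_0))$ and are solutions in $\Omega\cap B(x_0,R_0)$.

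\begin{cl}\label{cl:normal}
There are constants $C_1,\beta>0$ and a number $m_u\geq0$ with the following property. For all $x\in D$ and $0<s\leq1$, there is a set $E_u(x,s)\subset\Omega\cap B(x,6s)$ such that
\[
|E_u(x,s)|\gtrsim s^n\qquad\text{and}\qquad C_1^{-1}s^\beta m_u\leq u\leq C_1s^{-\beta}m_u\ \text{ on }E_u(x,s).
\]
\end{cl}

Take a chain from $x$ as in \eqref{eq:stop}, with $t=1$ and $r_0<s$. Let $i$ be the first index with $S_i\geq s$, and put $E_u(x,s)=T(u,B_i)$. Then $S_i<3s$ and $r_i\geq s/(2c)$. Since $S_{j-1}\leq(1-\frac1{2c})S_j$ for $j\leq l$, we have $l-i\lesssim1+\log(1/s)$. In view of \eqref{eq:chain}, it remains to show that $m(u,B)\lesssim m(u,B')$ for the last balls $B,B'$ of any two such chains starting in $D$. We can then take $m_u=m(u,B)$ for one of them.

The radii of $B$ and $B'$ lie in $[1/(2c),3]$. For small $\delta>0$, Lemma \ref{lem:core}(d) provides points $z,z'$ in their cores with
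\begin{equation}\label{eq:dense}
|B(z,\delta)\setminus T(u,B)|+|B(z',\delta)\setminus T(u,B')|\lesssim\delta^{n+1}.
\end{equation}
Moreover, $\sigma(z,z')\lesssim1$ by \eqref{eq:chain}. If $|z-z'|\leq\delta$ and $\delta$ is small, then $T(u,B)$ meets $T(u,B')$, and \eqref{eq:meet} applies.

If $|z-z'|>\delta$, join $z$ to $z'$ by a chain whose end radii are less than $\delta/6$. The sum of its radii lies between $4\delta$ and a constant. Let $i_1$ be the first index with $\sum_{j\leq i_1}r_j\geq\delta/6$, and let $i_2$ be the last index with $\sum_{j\geq i_2}r_j\geq\delta/6$. Both sums are less than $\delta/2$. Hence $i_1<i_2$, $B_{i_1}\subset B(z,\delta)$ and $B_{i_2}\subset B(z',\delta)$. For $i_1\leq i\leq i_2$ we have $r_i\geq\delta/(12c)$, so $i_2-i_1\lesssim1/\delta$. The sets $T(u,B_{i_1})$ and $T(u,B_{i_2})$ have measure $\gtrsim\delta^n$. By \eqref{eq:dense}, for a small fixed $\delta$ they meet $T(u,B)$ and $T(u,B')$, respectively. Now \eqref{eq:meet} and \eqref{eq:chain} complete the proof of Claim \ref{cl:normal}.

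\smallskip
If $m_u=0$, then letting $s\to0$ shows that $u=0$ in $D$, and the inequality in Definition \ref{def:BHP} is trivial. The same applies to $v$. So we may assume that $m_u=m_v=1$. By (F3), $\tilde u=u\one_D$ is a subsolution in $B(x_0,8)$, and it is locally bounded there.

\begin{cl}\label{cl:Carleson}
$\tilde u\lesssim1$ in $B(x_0,4)$.
\end{cl}

Suppose that $x\in D\cap B(x_0,5)$ and that $t=\tilde u(x)$ is large. Define $s\leq1/12$ by $C_1s^{-\beta}=t/2$, and let $b=\sup_{B(x,12s)}\tilde u$. The supersolution $b-\tilde u$ is at least $t/2$ on $E_u(x,s)$. By (F2), $b-t\gtrsim t$. So there is $x'\in D$ with
\[
|x'-x|\lesssim t^{-1/\beta}\qquad\text{and}\qquad\tilde u(x')\geq(1+\gamma)t,
\]
where $\gamma\gtrsim1$. If we start in $B(x_0,4)$ with $t$ large enough and iterate, the steps have total length less than $1$. Then $\tilde u$ is unbounded in $B(x_0,5)$, a contradiction. This proves Claim \ref{cl:Carleson}.

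\begin{cl}\label{cl:DG}
$u\lesssim v$ in $D\cap B(x_0,2)$.
\end{cl}

Let $h=\varepsilon\tilde u$ with $\varepsilon>0$ small. For $t>0$, put
\[
\mu(t)=t^{-p/2}\big(\cA(x,\nabla h)-\cA(x,t\nabla v)\big)\cdot(\nabla h-t\nabla v)\geq0 .
\]
By homogeneity, $\mu(t)$ is the sum of
\[
Q(t)=t^{-p/2}\cA(x,\nabla h)\cdot\nabla h+t^{p/2}\cA(x,\nabla v)\cdot\nabla v
\]
and a linear combination of $t^{p/2-1}$ and $t^{1-p/2}$. This gives Hara's identity \cite[(9)]{Ha} in the form
\[
\mu(te^\delta)+\mu(te^{-\delta})-2\cosh\big((\tfrac p2-1)\delta\big)\mu(t)=4\sinh\big(\tfrac{p-1}2\delta\big)\sinh\big(\tfrac\delta2\big)Q(t).
\]
Consequently,
\begin{equation}\label{eq:Hara}
|\nabla h|^p+|\nabla v|^p\lesssim(t''-t')^{-2}\big(\mu(t')+\mu(t'')\big)\qquad\text{for }1\leq t'<t''\leq2 .
\end{equation}

For $j\geq0$, put $t_j=2-2^{-j}$ and
\[
U_j=\{x\in D\cap B(x_0,2+2^{-j}):h>t_jv\},\qquad Z_j=\int_{U_j}\big(h^p+|\nabla h|^p+|\nabla v|^p\big).
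\]
By Claim \ref{cl:normal}, $v>0$ in $D$. On $U_0$ we have $|\nabla v|\leq h|\nabla\log v|$. Apply both parts of (F1) to the product of $h$ and a cutoff between $B(x_0,3)$ and $B(x_0,4)$. With Claim \ref{cl:Carleson}, this gives $Z_j\leq Z_0\lesssim\varepsilon^p$.

Suppose that $Z_j>0$. Take a cutoff $\zeta\in C_c^\infty(B(x_0,2+2^{-j}))$ that equals $1$ on $B(x_0,2+2^{-j-1})$ and has $|\nabla\zeta|\lesssim2^j$. The function $\psi=\zeta(h-t_jv)_+\in W_0^{1,p}(D)$ vanishes outside $U_j$, and $\|\nabla\psi\|_p\lesssim2^jZ_j^{1/p}$. Since $h>v$ on $U_j$, for $x\in U_j$ and $s\leq1$ we have
\[
|E_v(x,s)\cap U_j|\lesssim s^{-p\beta}Z_j .
\]
Put $\alpha=1/(n+p\beta)$ and $s=(CZ_j)^\alpha$ with $C$ large. If $\varepsilon$ is small, then $s\leq1$, and $\psi$ vanishes on at least half of $E_v(x,s)$. So the Poincar\'e inequality gives $\int_{B(x,6s)}\psi^p\lesssim s^p\int_{B(x,6s)}|\nabla\psi|^p$. Summing over a maximal $s$-separated subset of $U_j$, we obtain
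\begin{equation}\label{eq:FK}
\|\psi\|_p\lesssim2^js\,Z_j^{1/p}.
\end{equation}
For $t\in[t_j,2]$, test the equations for $h$ and $tv$ with $\zeta^2(h-tv)_+$ and subtract. By \eqref{eq:FK},
\[
\int_{\{h>tv\}}\zeta^2\mu(t)\lesssim2^j\int_{U_j}(|\nabla h|+|\nabla v|)^{p-1}\psi\lesssim4^js\,Z_j .
\]
Insert this in \eqref{eq:Hara}, with $t'=t_j$ and $t''=t_{j+1}$, to bound the gradient terms of $Z_{j+1}$. For the remaining term, use \eqref{eq:FK} and the inequality $h\leq2^{j+2}\psi$ on $U_{j+1}$. The result is
\[
Z_{j+1}\lesssim16^{pj}Z_j^{1+\alpha}.
\]
For a sufficiently small constant $\varepsilon$, induction gives $Z_j\leq16^{-pj/\alpha}Z_0\to0$. Hence $\varepsilon u\leq2v$ in $D\cap B(x_0,2)$, which is Claim \ref{cl:DG}.

\smallskip
Exchanging $u$ and $v$, we see that they are comparable on $D\cap B(x_0,2)\supset B_d(x_0,r)$. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

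\subsection{Proofs of Corollaries \ref{cor:CDC} and \ref{cor:stable}}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
(1) Condition (2) of Theorem \ref{thm:main} does not involve $\cA$, and H\"older's inequality gives $\kappa_q(B)\lesssim\kappa_p(B)^{q/p}$.

(2) If $(\Omega,\rho)$ is $(\eta_0,c)$-uniform, then so is $(\Omega,\sigma)$, since $\rho\leq\sigma$. Conversely, if $(\Omega,\sigma)$ is $(\eta_0,c)$-uniform, then \eqref{eq:volume} and Lemma \ref{lem:packing} give $\sigma\lesssim\rho$.

(3) A bi-Lipschitz change of variables transforms $\cA$ into an operator of the same class, and changes the distances in question by bounded factors. So the image domain satisfies the BHP for the transformed operator, and (1) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CDC}]
By Corollary \ref{cor:stable}(2), we may assume that $d$ is Euclidean or $d=\sigma$.

Suppose that the BHP holds, and let $B=B(z,r)$ be $\eta$-clear with $\eta$ small. Its core shows that $\frac12B$ meets $\Omega$ and that $\diam\Omega\geq r/2$. If $\frac12B$ contained a point $\xi\in\partial\Omega$, then $\kappa(B(\xi,r/4))\lesssim\eta$, contrary to the $p$-CDC. Hence $\frac12B\subset\Omega$. Now take the chains given by Theorem \ref{thm:main}(2). Each segment $[z_i,z_{i+1}]$ has length at most $r_i/4$ and distance at least $r_i/4$ from $\partial\Omega$. So the polygon through the centers is a uniform, respectively inner uniform, curve.

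Conversely, let $\gamma:[0,\ell]\to\Omega$ be such a curve with constant $c$, parametrized by arc length. Take $\delta>0$ smaller than $\ell$ and than the distances from its end points to $\partial\Omega$. Then
\[
r(t):=\frac{\delta+\min\{t,\ell-t\}}{4c}<\dist(\gamma(t),\partial\Omega).
\]
Put $t_0=0$ and $t_{i+1}=\min\{\ell,t_i+r(t_i)/8\}$. The balls $B(\gamma(t_i),r(t_i))$ have $\kappa=0$ and form a chain as in Definition \ref{def:cap uniform}. Theorem \ref{thm:main} now gives the BHP.
\end{proof}

\begin{exam}\label{ex}
Let
\[
\Omega=\R^n\setminus\bigcup_{a\in\mathbb Z^n}\overline B(a,\varepsilon_a),\qquad\text{where }0<\varepsilon_a\leq\tfrac14\ \text{ and }\ \sum_a\big(\log(1/\varepsilon_a)\big)^{1-n}<\infty .
\]
This smooth unbounded domain contains no ball of radius $\sqrt n$. So it is not inner uniform, and the BHP fails for $p>n$ by Corollary \ref{cor:CDC}. We show that the Euclidean BHP holds for $p=n$, and hence for all $p\leq n$.

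For $t\geq2$, subadditivity gives $\kappa_n(B(z,t))\lesssim\sum(\log(t/(2\varepsilon_a)))^{1-n}$, where the sum is over the holes that meet $\overline B(z,t)$. This tends to $0$ as $|z|+t\to\infty$. So, by Lemma \ref{lem:decay}(a), there is $T\geq1$ such that $B(z,t)$ is $\eta_0$-clear whenever $t\geq1/8$ and $\max\{|z|,t\}\geq T$.

The holes are round and at least $1/2$ apart. Hence points at distance at most $L$ are joined by $c(L)$-uniform curves. These provide the required chains when $|x-y|\leq1$. When $|x-y|>1$, choose centers $x',y'$ of lattice cubes outside $B(0,T)$, within distance $CT$ of $x$ and $y$. Follow a uniform curve from $x$ to the ball $B(x',1/8)$. Double the radius until it exceeds $T+4|x'-y'|$, move the center to $y'$, and descend to $y$ in the same way. This chain verifies condition (3) of Theorem \ref{thm:main}.
\end{exam}

\appendix

\section{Proofs of the auxiliary lemmas}

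\begin{proof}[Proof of Lemma \ref{lem:decay}]
(a) Multiply a test function for $\capa_p(\overline B\setminus\Omega,2B)$ by a cutoff between $B'$ and $2B'$, and apply the Poincar\'e inequality in $W_0^{1,p}(2B)$.

(b) We may assume that $\sup_{4B}v=1$. Then $h=1-v$ is a nonnegative supersolution in $4B$. By (F4), $v\not\equiv1$, so $h>0$. The function $\log h$ vanishes quasieverywhere on $\overline B\setminus\Omega$. Thus (F1) and (F4) give $\int_{2B}|\log h|^p\lesssim\eta^{-1}|B|$. Hence $h\geq\exp(-C\eta^{-1/p})$ on half of $2B$, and (F2) completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:core}]
Let $r=1$, and let $B$ be $\eta$-clear with $\eta$ small. Choose $\varphi\in C_c^\infty(2B)$ with $\varphi\geq1$ on $\overline B\setminus\Omega$ such that $\Phi=|\varphi|^p+|\nabla\varphi|^p$ satisfies $\int\Phi\lesssim\eta$. With $\mathcal M$ the Hardy--Littlewood maximal operator, put
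\[
G=\{z\in\tfrac12B:\mathcal M\Phi(z)\leq\sqrt\eta\}.
\]
The weak type inequality gives $|\frac12B\setminus G|\lesssim\sqrt\eta$. For small $\eta$ we have $|\varphi|\leq1/4$ on $G$, so $G\subset\Omega$.

(b) Let $z,z'\in G$ and $t=|z-z'|<1$. If $y\in B$ and the segment $[z,y]$ leaves $\Omega$, then $\int_{[z,y]}|\nabla\varphi|\geq1/2$. Integrating in polar coordinates, we see that the set of such $y\in B(z,t)$ has measure at most
\[
Ct^n\int_{B(z,t)}\frac{|\nabla\varphi(x)|}{|x-z|^{n-1}}\,dx\lesssim t^{n+1}\mathcal M|\nabla\varphi|(z)\leq t^n\eta^{1/(2p)}.
\]
The same holds for $z'$. So for small $\eta$, some $y\in B((z+z')/2,t/2)\subset B$ satisfies $[z,y]\cup[y,z']\subset\Omega$. This path has length at most $2t$.

(a) Multiplying $\varphi$ by a cutoff between $B(z,t)$ and $B(z,2t)$ gives $\kappa(B(z,t))\lesssim\mathcal M\Phi(z)\leq\sqrt\eta$. By (b), $G$ lies in one component $D$ of $\Omega\cap B$. The function
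\[
\omega=\one_D\min\{1,(2-4\varphi)_+\}
\]
is Lipschitz in $B$, vanishes near $B\setminus D$, equals $1$ on $G$, and satisfies $\int_B|\nabla\omega|^p\lesssim\eta$. Let $\chi\in C_c^\infty(B)$ be a cutoff equal to $1$ on $\frac12B$. Then $\omega\chi$ has compact support in $D$ and bounded energy, which proves the capacity bound.

(c) If $u=0$ in $D$, put $m=0$ and $g_\pm=0$. Otherwise $u>0$ in $D$. In that case, let $m$ be a median of $u$ on $G$, and put
\[
g_\pm=\omega\min\Big\{1,\frac{(\log(u/m))_\pm}{\log H}\Big\}.
\]
The logarithmic estimate in (F1), with the test function $\omega\chi$, gives
\[
\int_{\frac12B}|\nabla g_\pm|^p\leq C(n,p)\,\eta+C(n,p,\Lambda)(\log H)^{-p}.
\]
Each of $g_\pm$ vanishes on at least half of $G$. By the Poincar\'e inequality, a bound of the same form holds for $\int_{\frac12B}g_\pm^p$. The function $g=\omega-g_+-g_-$ takes values in $[0,1]$ and vanishes on $\frac12B\setminus T(u,B)$. If $\eta$ is small in terms of $n,p,\theta$, and $H$ is large, then
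\[
\int_{\frac12B}(1-g)\leq|\tfrac12B\setminus G|+\int_{\frac12B}(g_++g_-)\leq\theta|B| .
\]
This proves (c).

(d) The set $Z=\{z\in G\cap\frac14B:g(z)\geq1/2\}$ has measure at least $(4^{-n}-3\theta)|B|\gtrsim1$. Moreover,
\[
\int_Z|B(z,\delta)\setminus T(u,B)|\,dz\leq2\int_{B(0,\delta)}\int_{\frac14B}|g(z+y)-g(z)|\,dz\,dy\lesssim\delta^{n+1}\int_{\frac12B}|\nabla g|\lesssim\delta^{n+1}.
\]
So some $z\in Z$ has the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A01} H. Aikawa, \emph{Boundary Harnack principle and Martin boundary for a uniform domain}, J. Math. Soc. Japan 53 (2001), 119--145.

\bibitem{A04} H. Aikawa, \emph{Potential-theoretic characterizations of nonsmooth domains}, Bull. London Math. Soc. 36 (2004), 469--482.

\bibitem{A08} H. Aikawa, \emph{Equivalence between the boundary Harnack principle and the Carleson estimate}, Math. Scand. 103 (2008), 61--76.

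\bibitem{ALM} H. Aikawa, T. Lundh and T. Mizutani, \emph{Martin boundary of a fractal domain}, Potential Anal. 18 (2003), 311--357.

\bibitem{An} A. Ancona, \emph{Principe de Harnack \`a la fronti\`ere et th\'eor\`eme de Fatou pour un op\'erateur elliptique dans un domaine lipschitzien}, Ann. Inst. Fourier 28 (1978), 169--213.

\bibitem{Az} J. Azzam, \emph{Semi-uniform domains and the $A_\infty$ property for harmonic measure}, arXiv:1711.03088.

\bibitem{BM} M. T. Barlow and M. Murugan, \emph{Boundary Harnack principle and elliptic Harnack inequality}, arXiv:1701.01782.

\bibitem{CFMS} L. Caffarelli, E. Fabes, S. Mortola and S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981), 621--640.

\bibitem{Ch} A. Chen, \emph{Boundary Harnack principle on uniform domains}, arXiv:2402.03571.

\bibitem{Da} B. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. 65 (1977), 275--288.

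\bibitem{GGHW} S.-J. Gao, C.-Y. Guo, M. Huang and X. Wang, \emph{Characterizations of quasihyperbolic John domains and uniform domains in metric spaces}, arXiv preprint, December 2025.

\bibitem{Ha} T. Hara, \emph{Boundary Harnack principle for $p$-harmonic functions on uniform domains}, arXiv:2612.00618.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Dover, 2006.

\bibitem{JK} D. Jerison and C. Kenig, \emph{Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. 46 (1982), 80--147.

\bibitem{LN} J. Lewis and K. Nystr\"om, \emph{Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 765--813.

\bibitem{LS} J. Lierl and L. Saloff-Coste, \emph{Scale-invariant boundary Harnack principle in inner uniform domains}, Osaka J. Math. 51 (2014), 619--657.

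\bibitem{Ma} V. Maz'ya, \emph{Sobolev Spaces}, 2nd ed., Springer, 2011.

\bibitem{MS} V. Maz'ya and M. Shubin, \emph{Can one see the fundamental frequency of a drum?}, Lett. Math. Phys. 74 (2005), 135--151.

\bibitem{Va} J. V\"ais\"al\"a, \emph{Relatively and inner uniform domains}, Conform. Geom. Dyn. 2 (1998), 56--88.

\bibitem{Wu} J.-M. Wu, \emph{Comparisons of kernel functions, boundary Harnack principle and relative Fatou theorem on Lipschitz domains}, Ann. Inst. Fourier 28 (1978), 147--167.

\end{thebibliography}

\end{document}
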